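\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Rho}{\mathsf{P}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Ferrand--Obata theorems]{Ferrand--Obata theorems for complete parabolic geometries and for path geometries}
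\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{primary: 53C15; secondary: 53A20, 53B15, 53C24, 53C50}
\keywords{path geometry, parabolic geometry, Weyl structure, essential automorphism, Lichnerowicz conjecture}

\begin{document}

\begin{abstract}
The Weyl structures of a path geometry, or of any parabolic geometry, depend on a choice of scale. We ask when this choice can be made compatibly with all automorphisms. In real rank one, the answer is given by the Ferrand--Obata theorem and its extensions, but in higher rank the analogous statement is false. We prove that it becomes true for every type with simple Lie algebra once the Cartan connection is complete: either the automorphism group acts properly, and hence preserves a Weyl structure, or the geometry is a quotient of the universal covering of the homogeneous model. Completeness is needed only in the directions of the simple roots. For projective structures and indefinite conformal structures on closed manifolds, it suffices that every geodesic, respectively null geodesic, has projectively conjugate points.

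Our second main result needs no completeness. If a path geometry on a closed manifold has a non-compact automorphism group, then its paths are the geodesics of an affine connection. If in addition every path has conjugate points, they are the geodesics of a spherical space form.
\end{abstract}

\maketitle

\section{Introduction}

A path geometry on a manifold $N$ consists of one unparametrized curve through each point in each direction. This is the coordinate-free form of a system of second order ODE that goes back to J.\ Douglas \cite{Douglas}. In \cite{CG}, A.\ \v Cap and Z.\ Guo show by elementary means that a parametrization of the paths, called a \textit{scale}, determines a linear connection and further data, called a \textit{Weyl structure}, and that morphisms respect this construction. Since no scale is preferred, a basic question is whether some scale is preserved by all automorphisms. If so, the symmetries of the geometry are affine transformations of a connection. If not, the automorphism group is called \textit{essential}, and one expects the geometry to be very special.

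To put this into perspective, let us recall the case of conformal Riemannian structures, where the question is due to A.\ Lichnerowicz. By theorems of M.\ Obata, J.\ Ferrand and R.\ Schoen \cites{Obata,Ferrand,Schoen}, the conformal group acts properly, and hence preserves a metric in the class, except on the round sphere and on Euclidean space. Schoen also treated strictly pseudoconvex CR structures, and C.\ Frances \cite{Frances1} extended the result to all regular parabolic geometries of real rank one. J.\ Alt \cite{Alt} formulated the problem for general parabolic geometries in terms of Weyl structures. In higher rank, however, there are closed non-flat geometries with essential automorphisms. They were found for conformal structures in \cite{Frances2}, for CR structures in \cite{CCM}, and for many further types in \cite{Erickson1}.

The positive results in higher rank that we know of are of three kinds. Some assume that the group is very large \cite{BFM}, or that it has a fixed point of a special type \cites{NO,CM,Erickson2}. Some concern projective structures that come from a Riemannian or Randers metric \cites{Matveev,Zeghib,Randers}. Others concern one particular structure under assumptions like analyticity or local homogeneity, see \cites{MP,DFMPZ} for Lorentzian conformal structures and \cite{FMV} for three-dimensional path geometries.

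Our first main result, Theorem \ref{thm:main}, shows that all counterexamples have a common cause, namely incompleteness of the Cartan connection. It applies to every regular parabolic geometry with simple Lie algebra, on compact and non-compact manifolds, and it assumes nothing about the automorphism group, which may be discrete. If the constant vector fields belonging to the simple roots are complete, then the automorphism group acts properly unless the geometry is a quotient of the universal covering of the model. For each type, the hypothesis holds for all small deformations of the model, see Corollary \ref{cor:open}. In Section \ref{3}, we translate it into an oscillation condition involving the Ricci tensor. This proves the Lichnerowicz conjecture in the smooth category, in every indefinite signature, for closed manifolds all of whose null geodesics have projectively conjugate points. It does not settle the Lorentzian conjecture in general.

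Our second main result, Theorem \ref{thm:path}, concerns arbitrary path geometries on closed manifolds of any dimension. Unless the paths are the geodesics of an affine connection, the automorphism group is compact, so one of the Weyl structures of \cite{CG} is invariant. Together with the first result, this gives a characterization of spherical space forms in terms of the Schouten tensor of \cite{CG}.

The proof of Theorem \ref{thm:main} uses holonomy sequences, which are due to Frances \cite{Frances1}. The idea of modifying them by moving along root directions and by Weyl reflections is taken from work of Frances and K.\ Melnick \cite{FM}. In rank one, a contracting holonomy sequence kills the curvature directly. In higher rank it does not, because of resonances, and this is what the counterexamples exploit. We only deduce that the curvature and all its derivatives are \textit{polynomial} along contracted curves. Completeness lets us follow these curves to their points at infinity. Infinite order vanishing then propagates along a chain of reflections, somewhat as in the Mautner phenomenon.

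\section{Complete parabolic geometries}\label{2}

\subsection{The setting}\label{2.1}
We refer to \cite{Book} for background, and all objects are $C^\infty$. Let $G$ be a Lie group with finitely many components and simple Lie algebra $\fg$, such that $\Ad$ has finite kernel. Let $P\subset G$ be a parabolic subgroup corresponding to a grading $\fg=\fg_{-k}\oplus\dots\oplus\fg_k$, with $G/P$ connected. Let $(\cG\to M,\omega)$ be a Cartan geometry of type $(G,P)$ on a connected manifold $M$. Its curvature function $\kappa:\cG\to\Lambda^2(\fg/\fp)^*\otimes\fg$ satisfies $\kappa(up)=p^{-1}\cdot\kappa(u)$. The geometry is \textit{regular} if the values of $\kappa$ lie in the sum of the eigenspaces of the grading element with positive eigenvalue. In this case, the distribution $\omega^{-1}(\fg_{-1}\oplus\fp)$ is bracket generating. The automorphisms form a Lie group $\Aut$, which acts freely and properly on $\cG$, see \cites{Kobayashi,Frances1}. For $X\in\fg$, we write $\Fl^X_t$ for the flow of the constant vector field $\omega^{-1}(X)$.

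Choose a Cartan involution $\theta$, a maximal abelian subspace $\fa$ of its $(-1)$-eigenspace, and positive restricted roots, in such a way that the grading element $h_\fp$ is a dominant element of $\fa$. Let $KAN_+$ be the corresponding Iwasawa decomposition of the identity component of $G$. Let $N_-$ be opposite to $N_+$ and let $Z$ be the centralizer of $\fa$ in $K$. We put $B:=Z^0AN_+$, so $B\subset P$ and $P/B$ is compact. Lengths in $\fg$, in $G$ and in $\cG$ are measured using the inner product defined by $\theta$, left translations, and $\omega$, respectively.

\begin{definition}\label{def:complete}
The geometry is called \emph{root complete} if $\omega^{-1}(X)$ is a complete vector field for each simple restricted root $\alpha$ and each $X\in\fg_{-\alpha}$.
\end{definition}

This is automatic if $\fg_{-\alpha}\subset\fp$, so only the crossed roots matter. The usual notion of completeness asks the same for all $X\in\fg$, see \cite{EM} for a comparison with other notions. We can now state the first main result.

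\begin{theorem}\label{thm:main}
Let $(\cG\to M,\omega)$ be a regular, root complete parabolic geometry of type $(G,P)$, with $\fg$ simple and $M$ connected. Then at least one of the following holds.
\begin{itemize}
\item[(i)] The group $\Aut$ acts properly on $M$.
\item[(ii)] The geometry is flat, and its developing map identifies the universal covering of $M$ with the universal covering of $G/P$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:main}
(1) In case (i), $\Aut$ preserves a Riemannian metric and an exact Weyl structure, see \cite{Alt}, and it is compact if $M$ is compact. Moreover, its isotropy groups are compact subgroups of $P$, so $\dim\Aut\leq\dim K$.

(2) Normality of $\omega$ is not needed. Simplicity of $\fg$ cannot be omitted, as one sees from the product of a homogeneous model with a non-flat root complete geometry.
\end{remark}

After some preparation in \S\ref{2.2}, the proof has two steps. Proposition \ref{prop:dense} produces a dense set of points at which a sequence of automorphisms looks like a sequence in $A$. Proposition \ref{prop:vanish} shows that the curvature vanishes at these points.

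\subsection{Curves in root directions}\label{2.2}
For a curve $c$ in $G$ and $u\in\cG$, let $u*c$ be the curve starting at $u$ such that $\omega((u*c)')=c^{-1}c'$, as long as it exists. If $p$ is a curve in $P$, then the axioms of a Cartan connection give
\begin{equation}\label{eq:dev}
(up(0))*(cp)=(u*c)\,p,
\end{equation}
and one side exists if and only if the other does. We write $c\equiv\tilde c$ if two curves in $G$ differ by right multiplication by a curve in $B$.

Let $\alpha$ be a simple restricted root, with coroot $H_\alpha\in\fa$ and reflection $s_\alpha$. We call $X\in\fg_{-\alpha}$ \textit{normalized} if $Y:=-\theta X$ satisfies $[Y,X]=H_\alpha$. The normalized elements form a sphere in $\fg_{-\alpha}$. For each of them, we put $J:=X-Y$ and identify $X$, $Y$ and $H_\alpha$ with the matrices $E_{21}$, $E_{12}$ and $E_{11}-E_{22}$ in $\mathfrak{sl}(2,\mathbb R)$. Then $\exp(\phi J)$ is the rotation by the angle $\phi$. Any curve in $SL(2,\mathbb R)$ that starts at an upper triangular matrix with positive diagonal is of the form $\exp(\phi(t)J)\beta(t)$. Here $\phi(t)$ is the argument of the first column, $\phi(0)=0$, and $\beta(t)$ is upper triangular with positive diagonal. Such identities lift to the universal covering group, so they hold in $G$, and by \eqref{eq:dev} they can be transferred to $\cG$.

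Assume that the geometry is root complete. Applying the above to $\exp(tX)$, we get
\begin{equation}\label{eq:infty}
\Fl^X_t(u)=\Fl^J_{\arctan t}(u)\,\exp\big(\tfrac12\log(1+t^2)H_\alpha\big)\,n(t),\qquad n(t)\in N_+ .
\end{equation}
In particular, $\Fl^J_\phi$ is globally defined for $|\phi|<\pi/2$, so $\omega^{-1}(J)$ is complete. For each $\alpha$, we fix one normalized element and define the diffeomorphism $w_\alpha:=\Fl^J_{\pi/2}$ of $\cG$. It commutes with all automorphisms and satisfies
\begin{equation}\label{eq:refl}
w_\alpha(u\exp h)=w_\alpha(u)\exp(s_\alpha h)\qquad\text{for }h\in\fa .
\end{equation}
Indeed, if $\alpha(h)=0$, then $h$ commutes with $J$. If $h$ is a multiple of $H_\alpha$, one decomposes the curve $\exp(h)\exp(\phi J)$, $0\leq\phi\leq\pi/2$, as above.

The following lemma only concerns the group $G$. It says that the curves we need are either very short or belong to a compact family.

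\begin{lemma}\label{lem:curves}
Let $\alpha$ be a simple restricted root and let $\epsilon>0$. Then there is a compact set $\Omega\subset N_+$ with the following property. For any $b\in B$ and $X\in\fg_{-\alpha}$, we have $b\exp(tX)\equiv c(t)$ on $[0,1]$, for a curve $c$ with $c(0)=e$ that has one of the following forms.
\begin{itemize}
\item[(a)] $c(t)=m\exp(\phi(t)J)m^{-1}$, where $m\in\Omega$, $J$ comes from a normalized element of $\fg_{-\alpha}$, and $\phi$ is monotone with $\phi(0)=0$ and $|\phi|<\pi$.
\item[(b)] $c$ has length less than $\epsilon$.
\end{itemize}
If $\fg_\alpha$ is one-dimensional, one can always achieve (a) with $m=e$.
\end{lemma}
\begin{proof}
Put $N_{\pm\alpha}:=\exp(\fg_{\pm\alpha}\oplus\fg_{\pm2\alpha})$ and let $N'\subset N_+$ be the subgroup corresponding to the remaining positive roots. It is normalized by $N_{-\alpha}$, while $Z^0A$ normalizes $\fg_{-\alpha}$. Since $B=N_\alpha N'Z^0A$, we get $b\exp(tX)\equiv n\exp(t\tau X_0)$, where $n\in N_\alpha$, $\tau\geq0$ and $X_0$ is normalized. Let $Y_0$ and $J$ be associated to $X_0$. We can write $n=m\exp(\sigma Y_0)$ with $m\in N_\alpha$ and $\log m\perp Y_0$. The first column of $\exp(\sigma Y_0)\exp(t\tau X_0)$ is $(1+\sigma t\tau,t\tau)$, and its argument $\phi(t)$ is monotone with values in $[0,\pi)$. Hence
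$$b\exp(tX)\equiv m\exp(\phi(t)J).$$
If $\dim\fg_\alpha=1$, then $2\alpha$ is not a root, so $m=e$. In general, we put $\Omega:=\{m\in N_\alpha:|\log m|\leq R\}$, and it remains to obtain (b) for $m\notin\Omega$, provided that $R$ is large.

Write $m=am_0a^{-1}$ with $a=\exp(sH_\alpha)$ and $|\log m_0|=1$. Then $\log m_0\perp Y_0$, and $s$ is large if $R$ is large. Moreover, $a^{-1}\exp(\phi(t)J)\equiv\exp(\psi(t)J)$, where $\psi$ is monotone with $\psi(0)=0$ and $|\psi|<\pi$. So our curve is $\equiv am_0\exp(\psi(t)J)$.

Consider the orbit $\Sigma$ of the base point $o\in G/ZAN_+$ under the rank one subgroup generated by $N_{\pm\alpha}$, and put $\infty:=\exp(\frac\pi2J)o$. By the Bruhat decomposition, $N_\alpha$ acts simply transitively on $\Sigma\setminus\{o\}$ and $N_{-\alpha}$ acts simply transitively on $\Sigma\setminus\{\infty\}$. The circle $\exp(\mathbb RJ)o$ equals $\{o\}\cup\exp(\mathbb RY_0)\infty$. Since $m_0\notin\exp(\mathbb RY_0)$, the image of this circle under $m_0$ avoids $\infty$. Thus $m_0\exp(\psi J)\equiv\bar n(\psi)$ for a curve $\bar n:[-\pi,\pi]\to N_{-\alpha}$ with $\bar n(0)=e$. The pairs $(m_0,X_0)$ range over a compact set, so the length of $\bar n$ is bounded by a universal constant $C$. Hence $c(t):=a\bar n(\psi(t))a^{-1}$ has length at most $Ce^{-2s}$, which gives (b).
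\end{proof}

\subsection{Holonomy sequences}\label{2.3}
For sequences in $G$, write $g_k\sim g_k'$ if $g_k'g_k^{-1}$ stays in a compact set. Given a sequence $f_k\in\Aut$, we call a sequence $b_k\in B$ a \textit{holonomy sequence} at $u\in\cG$ if there are points $u_k\to u$ such that $f_k(u_k)b_k^{-1}$ stays in a compact subset of $\cG$. Any sequence $b_k'\sim b_k$ in $B$ is then a holonomy sequence at $u$, too.

For a unit vector $h\in\fa$, let $\cG_h$ be the set of all $u\in\cG$ with the following property: some sequence of automorphisms has a holonomy sequence at $u$ of the form $\exp(h_k)$, where $h_k\in\fa$, $|h_k|\to\infty$ and $h_k/|h_k|\to h$. By \eqref{eq:refl}, we get
\begin{equation}\label{eq:Gh}
w_\alpha(\cG_h)\subset\cG_{s_\alpha h}.
\end{equation}

\begin{proposition}\label{prop:dense}
Suppose that the geometry is regular and root complete, and that $\Aut$ does not act properly on $M$. Then the union of the sets $\cG_h\,AN_+$, over all dominant unit vectors $h\in\fa$, is dense in $\cG$.
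\end{proposition}
\begin{proof}
We first show that holonomy sequences change just as on the homogeneous model. Let $b_k$ be a holonomy sequence at $u$, say $f_k(u_k)=z_kb_k$ with $z_k$ in a compact set. For $p\in P$, compactness of $P/B$ shows that there is a holonomy sequence $\sim b_kp$ at $up$. We claim that likewise, for a simple root $\alpha$ and $X\in\fg_{-\alpha}$, there is a holonomy sequence $\sim b_k\exp X$ at $\Fl^X_1(u)$.

Choose $\epsilon>0$ such that the $\epsilon$-neighborhood of $\{z_k\}$ is relatively compact, and write $b_k\exp(tX)=c_k(t)\beta_k(t)$ according to Lemma \ref{lem:curves}. Then \eqref{eq:dev} gives
$$f_k(\Fl_1^X(u_k))=\Fl^X_1(z_kb_k)=(z_k*c_k)(1)\,\beta_k(1).$$
The points $(z_k*c_k)(1)$ stay in a compact set. In case (b), this follows from the choice of $\epsilon$. In case (a), they are of the form $\Fl^J_\phi(z_km)m^{-1}$, where $J$, $\phi$ and $m$ range over compact sets and $\omega^{-1}(J)$ is complete. Since $c_k(1)$ is bounded as well, $\beta_k(1)\sim b_k\exp X$, and the claim follows.

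Call $u\in\cG$ \textit{critical} if some sequence of automorphisms has a holonomy sequence at $u$ that tends to infinity. By assumption, there are automorphisms $f_k\to\infty$ and points $x_k\in M$ such that $x_k$ and $f_k(x_k)$ converge. This gives a holonomy sequence, which tends to infinity because $\Aut$ acts properly on $\cG$. So there is a critical point. By the above, the set of critical points is invariant under $P$ and under the flows $\Fl^X_t$ for $X\in\fg_{-\alpha}$ with $\alpha$ simple. These root spaces and $\fp$ generate $\fg_{-1}\oplus\fp$ as a $\fp$-module. By regularity, the corresponding constant vector fields are therefore bracket generating. Since $M$ is connected, Chow's theorem shows that every point of $\cG$ is critical.

Now let $U\subset\cG$ be open, take $u\in U$, and let $b_k\to\infty$ be a holonomy sequence at $u$. Write $b_k=l_k\exp(h_k)l_k'$ with $l_k,l_k'\in K$ and $h_k\in\fa$ dominant. Passing to a subsequence, we may assume that $l_k'\to l'$ and $h_k/|h_k|\to h$. Consider products $g=\exp(X_1)\cdots\exp(X_r)$, where each $X_j$ lies in $\fp$ or in the root space of a negative simple root, and $\sum|X_j|<\delta$. For small $\delta$, the point $u':=\Fl_1^{X_r}\circ\dots\circ\Fl_1^{X_1}(u)$ lies in $U$. By Chow's theorem in $G$, these products fill a neighborhood of $e$. So we can choose $g$ such that $l'g$ lies in the set $N_-ZAN_+$, which is open and dense in the identity component of $G$.

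For large $k$, we then get $l_k'g=\bar n_km_ks_k$ with convergent sequences $\bar n_k\in N_-$, $m_k\in Z$ and $s_k\to s$ in $AN_+$. As $h_k$ is dominant, $\exp(h_k)\bar n_k\exp(-h_k)$ is bounded, and hence $b_kg\sim\exp(h_k)s_k$. By the first part of the proof, $\exp(h_k)s_k$ is a holonomy sequence at $u'$. Thus $\exp(h_k)$ is a holonomy sequence at $u's^{-1}$, so $u'\in U\cap\cG_h\,AN_+$.
\end{proof}

\subsection{Vanishing of the curvature}\label{2.4}
The second step applies to any invariant density of positive homogeneity. We say that a function is \textit{flat} at a point if it vanishes to infinite order there.

\begin{proposition}\label{prop:vanish}
Suppose that the geometry is root complete. Let $\lambda\in\fa^*$ satisfy $\lambda(h_\fp)>0$, and let $v:\cG\to\mathbb R$ be a smooth $\Aut$-invariant function such that
$$v(u\exp(h)n)=e^{-\lambda(h)}v(u)\qquad\text{for }h\in\fa,\ n\in N_+.$$
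Then $v$ is flat at each point of $\cG_h$, for each dominant unit vector $h$.
\end{proposition}
\begin{proof}
Let $h\in\fa$ be any unit vector, let $u\in\cG_h$, and let $\alpha$ be a simple root with $\alpha(h)>0$. We claim that $v$ is flat at $u$ in each of the following two cases:
\begin{itemize}
\item[(A)] $\lambda(H_\alpha)>0$;
\item[(B)] $v$ is flat at $w_\alpha(u)$.
\end{itemize}
Let $X\in\fg_{-\alpha}$ be the normalized element used to define $w_\alpha$. Take weight vectors $Y_1,\dots,Y_r\in\fg$ for $\fa$, where $r\geq 0$, and let $\mu$ be the sum of their weights. Let $\mathcal Y$ be the differential operator $\omega^{-1}(Y_1)\cdots\omega^{-1}(Y_r)$ and put
$$F(t,z):=\big(\mathcal Y(v\circ\Fl^X_t)\big)(z),\qquad t\in\mathbb R,\ z\in\cG .$$
This is a smooth function, which is $\Aut$-invariant in $z$. For $h'\in\fa$, equivariance of $v$ and of the constant vector fields gives
$$F(t,z\exp h')=e^{(\mu-\lambda)(h')}F(e^{-\alpha(h')}t,z).$$
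Now let $f_k(u_k)=z_k\exp(h_k)$ as in the definition of $\cG_h$. Differentiating $j$ times with respect to $t$, we obtain
$$(\partial_t^jF)(t,u_k)=e^{(\mu-\lambda-j\alpha)(h_k)}\,(\partial_t^jF)(e^{-\alpha(h_k)}t,z_k).$$
For fixed $t$, the last factor is bounded, since $\alpha(h_k)\to+\infty$ and $z_k$ stays in a compact set. If $j$ is so large that $(\mu-\lambda-j\alpha)(h)<0$, the first factor tends to zero. Hence $(\partial^j_tF)(t,u)=0$ for all $t$, so \textit{$F(t,u)$ is a polynomial in $t$}.

On the other hand, \eqref{eq:infty} shows that
$$F(t,u)=(1+t^2)^{-\lambda(H_\alpha)/2}\,\Phi(\arctan t),\qquad\text{where }\Phi(\phi):=\big(\mathcal Y(v\circ\Fl^J_\phi)\big)(u).$$
The function $\Phi$ is smooth on all of $\mathbb R$. In case (A), this implies that $F(t,u)\to0$ for $t\to+\infty$. In case (B), the function $(\phi,z)\mapsto v(\Fl^J_\phi(z))$ is flat at $(\pi/2,u)$. Then $\Phi$ is flat at $\pi/2$, and again $F(t,u)\to0$ for $t\to+\infty$. In both cases the polynomial vanishes, so $(\mathcal Yv)(u)=F(0,u)=0$. Since $\mathcal Y$ was arbitrary, the claim follows.

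The dominant element $h_\fp$ is a non-negative linear combination of the simple coroots. Hence there is a simple root $\alpha_0$ with $\lambda(H_{\alpha_0})>0$. Let $h$ be a dominant unit vector. Since $\fg$ is simple, the restricted Weyl group acts irreducibly on $\fa$, so $\alpha_0$ does not vanish identically on the orbit of $h$. Applying $s_{\alpha_0}$ if necessary, we find an element $h'$ of this orbit with $\alpha_0(h')>0$. Any element of the orbit can be moved to the dominant one by repeatedly reflecting in simple roots that are negative on it. Reversing this process, we get simple roots $\alpha_1,\dots,\alpha_l$ and elements
$$h^0=h,\qquad h^i=s_{\alpha_i}h^{i-1},\qquad h^l=h',\qquad\text{such that }\alpha_i(h^{i-1})>0 .$$
For $u^0\in\cG_h$, put $u^i:=w_{\alpha_i}(u^{i-1})$, so $u^i\in\cG_{h^i}$ by \eqref{eq:Gh}. By case (A), $v$ is flat at $u^l$. By case (B), it is then flat at $u^{l-1},\dots,u^0$.
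\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that $\Aut$ does not act properly, and let $\mathbb W$ be the linear span of the values of $\kappa$. This is a $P$-module. If it is non-zero, then $\mathbb W^*$ contains a non-zero weight vector $\ell$ for $\fa$ that is fixed by $N_+$, and $v:=\ell\circ\kappa$ is not identically zero. This function has the equivariance required in Proposition \ref{prop:vanish} for a weight $\lambda$ of $\mathbb W$, and $\lambda(h_\fp)>0$ by regularity. So $v$ vanishes on $\cG_h\,AN_+$ for all dominant $h$. This contradicts Proposition \ref{prop:dense}, whence $\kappa=0$.

Consequently, $\omega^{-1}$ is a homomorphism from $\fg$ to the Lie algebra of vector fields on $\cG$, and its image is generated by complete vector fields. By a theorem of R.\ Palais \cite{Palais}, a finite dimensional Lie algebra of vector fields with this property consists of complete vector fields. The developing map of a complete flat Cartan geometry is a covering, see Chapter 5 of \cite{Sharpe}, so we obtain (ii).
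\end{proof}

Root completeness is stable at the homogeneous model, so the theorem applies to an open set of geometries of each type.

\begin{corollary}\label{cor:open}
Every regular Cartan connection $\omega$ on $G\to G/P$ that is sufficiently $C^0$-close to the Maurer--Cartan form either is flat or has a compact automorphism group.
\end{corollary}
\begin{proof}
Choose a compact set $C\subset G$ with $CB=G$. Let $L$ be a bound for the lengths of all curves provided by Lemma \ref{lem:curves} for $\epsilon=1$. Suppose that $|\omega(\xi)|\geq\frac12|\xi|$ for all tangent vectors $\xi$ at points of the closed $3L$-neighborhood of $C$, where $|\xi|$ and the neighborhood refer to the left invariant metric. If $u\in C$ and $c$ has length at most $L$, then $u*c$ cannot leave this compact set, so it exists. By \eqref{eq:dev}, $\Fl^X_1(ub)$ exists for all $b\in B$ and all $X\in\fg_{-\alpha}$ with $\alpha$ simple. So $\omega$ is root complete and Theorem \ref{thm:main} applies.
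\end{proof}

\section{Conjugate points}\label{3}
If the crossed roots have multiplicity one, root completeness is a statement about linear second order ODE. We make this explicit for two structures on a connected manifold $N$ of dimension $d$.
\begin{itemize}
\item The projective class of a torsion-free connection, with $d\geq2$. Here we put $d':=d-1$ and consider all geodesics.
\item The conformal class of a metric of signature $(p,q)$, with $p,q\geq1$ and $d\geq3$. Here we put $d':=d-2$, and the word geodesic will always mean null geodesic.
\end{itemize}
Along a maximal, affinely parametrized geodesic $\gamma$, consider the equation
\begin{equation}\label{eq:hill}
\ddot\rho+\tfrac1{d'}\Ric(\dot\gamma,\dot\gamma)\,\rho=0 .
\end{equation}
Quotients of its solutions are the classical projective parameters, which depend only on the projective, respectively conformal, class, see \cite{Markowitz} for the second case. We call two distinct points of $\gamma$ \textit{(projectively) conjugate} if a non-zero solution of \eqref{eq:hill} vanishes at both. We call $\gamma$ \textit{oscillatory} if the solutions have infinitely many zeros towards both ends. For projective structures, the relation of this equation to completeness was studied in \cite{McKay}.

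\begin{theorem}\label{thm:conj}
Suppose that every geodesic is oscillatory, or that $N$ is closed and every geodesic contains a pair of conjugate points. Then the group of projective, respectively conformal, transformations acts properly on $N$, with the following exceptions: the universal covering of $N$ is projectively equivalent to the round sphere, respectively conformal to the universal covering of $(S^p\times S^q,g_{S^p}\oplus-g_{S^q})$.
\end{theorem}
\begin{proof}
We first reduce the second hypothesis to the first. If we parametrize the geodesics by the arc length of an auxiliary Riemannian metric, they become the orbits of a flow on a compact manifold. Then \eqref{eq:hill} becomes a linear equation whose coefficients are smooth functions on this manifold. Let $U_T$ be the set of points whose orbit has a pair of conjugate points at times in $(-T,T)$. Non-zero solutions have simple zeros, so $U_T$ is open. By compactness, some $U_T$ is everything. By Sturm's separation theorem, every solution then has a zero in every interval of length $2T$.

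The normal Cartan geometries of our two structures are regular, with $\fg=\mathfrak{sl}(d+1,\mathbb R)$ and $\fg=\mathfrak{so}(p+1,q+1)$, respectively. There is just one crossed simple root $\alpha$, and $\fg_{-\alpha}\subset\fg_{-1}$ is a line, which is null in the conformal case. Let $X$ be a normalized element of this line. The given connection defines a reduction of $\cG$ to the Levi subgroup of $P$. The pullback of $\omega$ to this reduction is the sum of the soldering form, the connection form and the Schouten tensor, see Section 5.1 of \cite{Book}.

Take a point $u$ of the reduction. Let $\gamma$ be the geodesic whose initial vector is represented by $X$ in the frame $u$, and let $\tilde\gamma$ be the parallel frame along $\gamma$ that starts at $u$. Then
$$\omega(\tilde\gamma'(t))=X-\tfrac1{d'}\Ric(\dot\gamma,\dot\gamma)\,Y+Z'(t),$$
where $Z'(t)$ lies in the Lie algebra of the subgroup $N'$ from the proof of Lemma \ref{lem:curves}. Hence $\tilde\gamma=u*c$ with $c\equiv c_1$, where $c_1$ is the curve in $SL(2,\mathbb R)$ given by $c_1(0)=e$ and $c_1^{-1}c_1'=X-\frac1{d'}\Ric(\dot\gamma,\dot\gamma)Y$. The first column of $c_1$ is a fundamental system for \eqref{eq:hill}. Its argument $\phi(t)$ is strictly increasing, and since $\gamma$ is oscillatory, it takes all real values. As $c\equiv\exp(\phi(t)J)$, formula \eqref{eq:dev} shows that $\Fl^J_\phi(u)$ exists for all $\phi\in\mathbb R$.

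Every point of $\cG$ is of the form $un$, with $u$ in the reduction and $n\in N_+$. The last statement of Lemma \ref{lem:curves} and \eqref{eq:dev} now show that $\Fl^X_t(un)$ exists for all $t$. So the geometry is root complete, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:conj}
(1) The first part of the proof also shows that, on a closed manifold, the hypothesis persists under $C^1$-small changes of the connection, respectively $C^2$-small changes of the metric. For example, it holds for all metrics close to $g_1\oplus-g_2$, where $g_1$ and $g_2$ are Riemannian metrics on closed manifolds with $\Ric_{g_1}\geq0$ and $\Ric_{g_2}>0$. Each of these metrics has a compact conformal group or is conformally flat.

(2) One really needs conjugate points on all geodesics. The Riemannian product $S^2\times T^2$ is not projectively flat, and $SL(2,\mathbb Z)$ acts on it by affine transformations. All its geodesics have conjugate points, except those that are tangent to the torus.
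\end{remark}

\section{Path geometries on closed manifolds}\label{4}

\subsection{Statement of the result}\label{4.1}
Let $N$ be a connected manifold of dimension $n+1\geq2$. We allow the paths to be oriented, so there is one path through each ray in $TN$. This includes the unoriented case, as well as the geodesics of any Finsler metric. As in \S 2.1 of \cite{CG}, the ray bundle $M$ of $N$ then carries an oriented line bundle $E$, tangent to the lifted paths, and the vertical bundle $V$. These define a regular parabolic geometry on $M$ with $\fg=\mathfrak{sl}(n+2,\mathbb R)$. An \textit{automorphism} is a diffeomorphism of $N$ that maps oriented paths to oriented paths. A \textit{scale} is a positive section $\xi_0$ of $E$.

Let $\Rho$ be the Schouten tensor of $\xi_0$, with the sign convention of Definition 4.6 of \cite{CG}, so $-n\Rho(\xi_0,\xi_0)$ is the trace of the Jacobi endomorphism. Along a flow line of $\xi_0$, the invariant second order operator from \S 4.6 of \cite{CG} gives the equation
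$$\ddot\rho-\Rho(\xi_0,\xi_0)\,\rho=0 .$$
The zeros of its solutions define \textit{conjugate points} on each path, independently of the scale. For the geodesics of an affine connection, one may locally use a scale that induces affine parameters, and this recovers \eqref{eq:hill}.

\begin{theorem}\label{thm:path}
Consider a path geometry on a closed connected manifold $N$ of dimension at least two.

(1) If the paths are not the geodesics of an affine connection, then the automorphism group is compact. In particular, it preserves a scale and the Weyl structure determined by that scale.

(2) Suppose that every path contains a pair of conjugate points, for example, that $\Rho(\xi_0,\xi_0)<0$ everywhere for some scale $\xi_0$. If the automorphism group is not compact, then the paths are the geodesics of a Riemannian metric of constant positive curvature.
\end{theorem}

By Remark \ref{rem:conj} (2), the conclusion of part (2) fails without the additional hypothesis. Part (1) is similar in spirit to the conformal Finsler theorem of \cite{MRTZ}. There, the Finsler data give rise to a Riemannian metric by averaging. Here we use the Douglas tensor instead.

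\subsection{The Douglas tensor}\label{4.2}
In local coordinates, the paths are the solutions of a system $\ddot x=F(x,\dot x)$, where $F(x,y)$ is smooth for $y\neq0$ and positively homogeneous of degree two in $y$. The function $F$ is determined up to adding a term $p(x,y)y$, so $\Pi:=F-\frac1{n+2}(\operatorname{div}_yF)\,y$ is determined uniquely. By \cite{Douglas}, the third derivative $\partial_y^3\Pi$ is independent of the coordinates. For each $x\in N$, it defines a smooth map
$$\cD_x:T_xN\setminus\{0\}\to S^3T_x^*N\otimes T_xN,\qquad y\mapsto\cD_{x,y},$$
which is positively homogeneous of degree $-1$. It vanishes for all $x$ if and only if the paths are the geodesics of an affine connection. Let $N_\cD$ be the open set of all $x$ with $\cD_x\neq0$. We fix a Riemannian metric on the closed manifold $N$.

\begin{lemma}\label{lem:douglas}
Let $C\subset N_\cD$ be compact. Then there is a constant $c>0$ with the following property. Let $x\in C$ and $x'\in N$, and let $A:T_xN\to T_{x'}N$ be a linear isomorphism with $A^*\cD_{x'}=\cD_x$. Then the largest and smallest singular values of $A$ satisfy $\sigma_{\max}\leq c\,\sigma_{\min}^2$. In particular, $\sigma_{\min}\geq1/c$, and the stabilizer of $\cD_x$ in $GL(T_xN)$ is compact.
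\end{lemma}
\begin{proof}
We first show that for $x\in N_\cD$ and $z\neq0$, the function $y\mapsto\cD_{x,y}(z,z,z)$ is not identically zero. Otherwise, for $y\neq0$ in a hyperplane complementary to $z$, we would have $\Pi(y+tz)=\Pi_2(y)+t\Pi_1(y)+t^2\Pi_0(y)$, with $\Pi_j$ positively homogeneous of degree $j$. Then $\Pi(z+sy)=\Pi_0(y)+s\Pi_1(y)+s^2\Pi_2(y)$ for $s>0$. Since $\Pi$ is smooth at $z$, Taylor's formula shows that each $\Pi_j$ is a homogeneous polynomial. Thus $\Pi$ is quadratic and $\cD_x=0$, a contradiction.

For unit vectors $z,e\in T_xN$, the quantity
$$\max_{|y|=1}|\langle y,e\rangle|\,|\cD_{x,y}(z,z,z)|$$
is therefore positive. It depends continuously on $(x,z,e)$, so over $C$ it is bounded below by some $\delta>0$. Let $c_0$ bound the norm of $\cD_{x',y}$ for all $x'\in N$ and all unit vectors $y$. Now choose $z$ and $e$ with $|Az|=\sigma_{\min}$ and $|Ae|=\sigma_{\max}$. Then $|Ay|\geq\sigma_{\max}|\langle y,e\rangle|$, and $\cD_{x,y}(z,z,z)=A^{-1}\cD_{x',Ay}(Az,Az,Az)$. By homogeneity, we get
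$$|\langle y,e\rangle|\,|\cD_{x,y}(z,z,z)|\leq c_0\,\sigma_{\min}^2/\sigma_{\max},$$
so we can take $c=c_0/\delta$. Since $\sigma_{\min}\leq\sigma_{\max}$, it follows that $\sigma_{\min}\geq1/c$. The stabilizer is thus a closed subgroup whose elements have uniformly bounded inverses, so it is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:path}]
(1) By assumption, $N_\cD$ contains a closed ball $C$. Let $f_k$ be any sequence of automorphisms. Since $\vol(f_k(C))\leq\vol(N)$, there are points $x_k\in C$ at which the absolute value of the Jacobian of $f_k$ is at most $\vol(N)/\vol(C)$. So the smallest singular value of $T_{x_k}f_k$ is bounded above. By Lemma \ref{lem:douglas}, the maps $T_{x_k}f_k$ and their inverses are bounded. Passing to a subsequence, we may assume that $x_k\to x\in C$ and that $f_k(x_k)$ converges, and we choose coordinates around the two limits.

We claim that the derivatives of $f_k$ at $x_k$ of any fixed order are bounded. Assume that this holds up to order $r\geq1$. Let $A_k$ be the Jacobi matrix of $f_k$, and differentiate the identity $A_k^*(\cD\circ f_k)=\cD$ at $x_k$ in constant directions $z_1,\dots,z_r$. Derivatives of $f_k$ of order $r+1$ occur only in the term
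$$\big(A_k^{-1}\partial_{z_1}\cdots\partial_{z_r}A_k\big)\bullet\cD_{x_k},$$
where $\bullet$ denotes the infinitesimal action of $\mathfrak{gl}(n+1,\mathbb R)$. All other terms are bounded on the unit sphere, so this term is bounded, too. Suppose that the derivatives of order $r+1$ are unbounded. Dividing by their norm and passing to a limit, we obtain a non-zero tensor $\Gamma\in S^{r+1}T_x^*N\otimes T_xN$ such that each endomorphism $\Gamma(z_1,\dots,z_r,\,\cdot\,)$ annihilates $\cD_x$. By Lemma \ref{lem:douglas}, all these endomorphisms are skew symmetric for one inner product. Then $\langle\Gamma(z_1,\dots,z_r,z),z'\rangle$ is symmetric in $(z_r,z)$ and skew symmetric in $(z,z')$, so $\Gamma=0$. This contradiction proves the claim.

The action of an automorphism on the fiber of the Cartan bundle $\cG$ over a point of $M$ is a continuous function of the two-jet of its lift to $M$ at that point, see \S 4.1 and \S 4.3 of \cite{CG}. Hence there is a convergent sequence $u_k\in\cG$ such that $f_k(u_k)$ stays in a compact set. Since the action on $\cG$ is proper, a subsequence of $f_k$ converges smoothly to an automorphism. So the automorphism group is compact. Averaging a scale over this group gives an invariant scale, and its Weyl structure is invariant by Remark 2.4 (2) of \cite{CG}.

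(2) If $\Rho(\xi_0,\xi_0)<0$, then this function is bounded away from zero and $\xi_0$ is complete, since $M$ is compact. So Sturm's comparison theorem provides conjugate points on every path. Now suppose that the automorphism group is not compact. By part (1), the paths are the geodesics of an affine connection, which we may take to be torsion-free. By Theorem \ref{thm:conj}, $N$ is the quotient of the sphere by a finite group of projective transformations. Such a group is conjugate to a subgroup of $O(n+2)$, which completes the proof.
\end{proof}

\end{document}
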